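# Birch's theorem with linearly many variables, in all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hardy–Littlewood asymptotic formula, the Hasse principle and weak approximation for every nonsingular system of $R$ integral forms of degrees at most $D$ in $n\gg_D R$ variables. The degrees may differ, and no genericity is assumed. For forms of a single degree $d$, the condition $n>d2^dR$ suffices. The starting point is an integer version of Lovett's lemma that lower-order terms cannot increase the bias of a multilinear form.

## 1. Introduction

A *system* is a family $\mathbf F=(F^{(2)},\dots,F^{(D)})$, where $F^{(k)}$ is a tuple of $r_k\ge0$ integral forms of degree $k$ in $n$ variables. Put $R=\sum r_k$ and $\mathcal D=\mathcal D(\mathbf F)=\sum kr_k$. The system is *nonsingular* if its Jacobian has rank $R$ at every nonzero complex zero.

Fix a box $\mathcal B\subset[-1,1]^n$, a modulus $M$ and $x_0\in\mathbb Z^n$. Let $\mathcal N(P)$ count the integer zeros $x\in P\mathcal B$ of $\mathbf F$ with $x\equiv x_0\pmod M$. The expected formula is
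$$\mathcal N(P)=\sigma_\infty\prod_p\sigma_p\cdot P^{n-\mathcal D}+O(P^{n-\mathcal D-\delta})\quad\text{for some }\delta>0.\tag{1}$$
Here $\sigma_\infty,\sigma_p$ are the usual local densities [BH, §2]. The main term can grow only if $n>\mathcal D\ge2R$. The problem is whether a number of variables linear in $R$ always suffices.

### Previous results

For nonsingular systems, (1) is known in the following ranges.

* **One degree $d$.** Birch [B] requires $n\ge R(R+1)(d-1)2^{d-1}+R$.
* **Quadrics or cubics.** Rydin Myerson's repulsion method requires $n\ge9R$ for quadrics [RM1] and $n\ge25R$ for cubics [RM2]. Kim and Yeon [KY] recently reached $n\ge4R+1$ for quadrics.
* **One degree $d\ge4$, generic systems only.** Rydin Myerson [RM3] requires $n>d2^dR+R$.
* **Differing degrees.** The bounds of Schmidt [S] and Browning–Heath-Brown [BH] are quadratic in $R$. By [BH], $n>\mathcal D^22^{D-1}$ suffices.

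Sharper results exist for one or two forms; see [DW], [Y] and their references.

In [RM3], Rydin Myerson announced future work removing genericity at the cost of more variables. Yeon [Y, §1] reports that Rydin Myerson has improved on [BH] for many equations by "$p$-adic repulsion". I have not seen a statement of either result, and I claim no priority for the idea of using $p$-adic separation.

### New results

For a form $F$, let $\operatorname{rk}F$ be the codimension of $\{\nabla F=0\}$ in $\mathbb C^n$. The *rank* of a system is the minimum of $\operatorname{rk}(a\cdot F^{(k)})$ over all $k$ and all nonzero $a\in\mathbb C^{r_k}$. The empty system has infinite rank. Define
$$C_1=1,\qquad C_D=24D\,2^D\,C_{D-1}.$$

**Theorem 1.** *Formula (1) holds for every system of $R$ forms of degrees at most $D$ whose rank is at least $C_DR$.*

**Theorem 2.** *Suppose all $R$ forms have degree $d\ge2$. Then (1) holds if either (a) the rank exceeds $d2^dR$, or (b) the system is nonsingular and $n>d2^dR$.*

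By [BH, §3], a nonsingular system can be replaced by an equivalent "optimal" system, which generates the same ideal. By [BH, Lemma 3.1], that system has rank at least $n-R+1$. Our singular series and integral converge absolutely, so the standard deductions of [BH, §1] give the following.

**Corollary.** *A smooth complete intersection in $\mathbb P^{n-1}_{\mathbb Q}$ of $R$ hypersurfaces of degrees in $[2,D]$ satisfies the Hasse principle, weak approximation and the Manin–Peyre asymptotic whenever $n\ge(C_D+1)R$.*

The order of growth in $R$ is optimal. The constant $C_D=2^{D^2/2+O(D\log D)}$ is not optimised, and [BH] remains better for small $R$. For $d\ge4$ and $R\ge2$, Theorem 2 removes the genericity hypothesis of [RM3] while using fewer variables. For cubics it replaces $25R$ by $24R+1$.

### Method

Lovett [Lo, Lemma 2.1] showed that, over a finite field, the bias of a multi-affine function is at most the bias of its top multilinear part. He deduced that analytic rank is subadditive and monotone under restriction. We prove versions of these facts over $\mathbb Z$, and prove monotonicity relative to a multilinear variety.

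Subadditivity keeps the large values of an exponential sum apart. Relative monotonicity allows us to use this when the sum runs only over the zeros of the lower-degree forms. The Weyl differencing that retains those lower-degree equations is as in Yeon [Y]. We apply it to a pseudorandom majorant, in the spirit of Green and Tao [GT], and prove the pseudorandomness by induction on the degree.

## 2. Conventions

Write $e(t)=e^{2\pi it}$ and $\mathbb T=\mathbb R/\mathbb Z$. The parameter $P$ is large. Implied constants may depend on the fixed systems, on $\mathcal B$ and $M$, and on fixed parameters such as $\varepsilon,\eta$. They are uniform in primes, phases, weights and right-hand sides of equations.

Let $\Delta_hf(x)=f(x+h)-f(x)$. The polarisation of a form $F$ of degree $k$ is the multilinear form $F[h_1,\dots,h_k]=\Delta_{h_1}\cdots\Delta_{h_k}F$. We write $h_I=(h_i)_{i\in I}$ and $\Delta_{h_I}=\prod_{i\in I}\Delta_{h_i}$. We use three standard facts.

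**(G1)** Pulling back an algebraic cone by a linear map does not increase its codimension. Hence a linear substitution does not increase $\operatorname{rk}F$. Also, the cone $\{F[h_1,\dots,h_{k-1},\cdot]=0\}$ has codimension at least $\operatorname{rk}F$, since $F[y,\dots,y,\cdot]=(k-1)!\,\nabla F(y)$.

**(G2)** A variety of dimension $t$, defined by equations of bounded degree, has $O(L^t)$ integer points in any cube of side $L\ge1$. The same holds for a variety modulo $p$ if $L=O(p)$.

**(G3)** A lower bound for the rank of a system persists over $\overline{\mathbb F}_p$ for all large $p$, since it is a first-order statement.

For $u:\mathbb Z^n\to\mathbb C$, let $\|u\|_A$ be the least total variation of a measure $\mu$ on $\mathbb T^n$ with $u(x)=\int e(\xi\cdot x)\,d\mu(\xi)$. This norm is submultiplicative and does not increase under integral affine substitutions. Moreover:

* the indicator of a box with sides $O(P)$ has norm $O((\log P)^n)$;
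* a bounded function of $x\bmod q$ has norm $O(q^n)$;
* $\psi(x/P)$ has norm at most $\|\widehat\psi\|_1$ for $\psi\in C_c^\infty(\mathbb R^n)$.

A *$P$-weight* is a function $u$ supported in $[-P,P]^n$ with $\|u\|_A\le1$.

## 3. Lovett's lemma over the integers

Let $w_L(x)=\exp(-\pi|x|_2^2/L^2)$. Let $\Lambda\subset\mathbb Z^n$ be a subgroup of rank $m$, let $\Lambda^*$ be its dual lattice, and let $\xi_\Lambda$ be the projection of $\xi\in\mathbb R^n$ to its span. Poisson summation gives
$$\theta_\Lambda(L,\xi):=\sum_{x\in\Lambda}w_L(x)e(\xi\cdot x)=\frac{L^m}{\det\Lambda}\sum_{y\in\Lambda^*}\exp(-\pi L^2|y-\xi_\Lambda|_2^2)>0.$$
Translating the lattice or the Gaussian multiplies the terms on the right by factors of modulus at most $1$. Thus
$$\Big|\sum_{x\in z+\Lambda}w_L(x-v)e(\xi\cdot x)\Big|\le\theta_\Lambda(L,\xi).\tag{2}$$
If $K$ is a positive integer and $KL'\le L$, then comparing the term $y$ with the term $Ky$ gives
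$$L^{-m}\theta_\Lambda(L,\xi)\le L'^{-m}\theta_\Lambda(L',K\xi).\tag{3}$$

**Lemma 3.** *Let $h=(h_1,\dots,h_D)\in(\mathbb Z^n)^D$. Let each $M_j$ be an integral multilinear form in some nonempty subset of the $h_i$, and put $Y_c=\{h:M_j(h)=c_j\text{ for all }j\}$. Let $\varphi$ be a real multi-affine function with $D$-linear part $T$. Then, for every real $v$,*
$$\Big|\sum_{h\in Y_c}w_L(h-v)e(\varphi(h))\Big|\le\sum_{h\in Y_0}w_L(h)e(T(h)).$$

*Proof.* Fix $h_2,\dots,h_D$ satisfying the equations that do not involve $h_1$. The permitted $h_1$ form a coset of a subgroup, or the empty set. Apply (2) and sum over $h_2,\dots,h_D$.

The result is a nonnegative sum of the original type. In it, $v_1=0$, the equations involving $h_1$ have right-hand side $0$, and the terms of $\varphi$ not involving $h_1$ have been deleted. Repeat for $h_2,\dots,h_D$. ∎

Define the *bias* of a real $D$-linear form at scale $L\ge1$ by
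$$b_L(T)=L^{-nD}\sum_hw_L(h)e(T(h)).$$
It is positive, and $b_L(0)\ge1$. Lovett's subadditivity becomes
$$b_L(T)\,b_L(T')\ll b_{L/\sqrt2}(T-T').\tag{4}$$
Indeed, the left side equals
$$L^{-2nD}\sum_zw_{\sqrt2L}(z)\sum_hw_{L/\sqrt2}(h+z/2)\,e\big(T(h)-T'(h+z)\big),$$
and Lemma 3 applies to the inner sum.

Now let $F$ be an $r$-tuple of forms of degree $D\ge2$ and rank at least $g\ge1$. Write $T_\alpha$ for the polarisation of $\alpha\cdot F$. For a prime $p$ and an integer $J\ge0$, put
$$\mathcal A_p=\{\alpha\in\mathbb T^r:b_p(T_\alpha)>p^{-g/3}\},\qquad \mathcal E_{p,J}=\{\alpha:p^j\alpha\in\mathcal A_p\text{ for }0\le j\le J\}.$$
Both sets contain $0$.

**Lemma 4.** *For all large $p$ and all $J$, the set $\mathcal E_{p,J}$ meets each coset of $p^{-J-1}\mathbb Z^r/\mathbb Z^r$ at most once. In particular, its measure is at most $p^{-(J+1)r}$.*

*Proof.* Suppose two distinct points of $\mathcal E_{p,J}$ lie in one coset. Multiplying by a suitable $p^j$ with $j\le J$ gives two points of $\mathcal A_p$ with difference $a/p$, where $a\not\equiv0\pmod p$. By (4), $b_L(T_{a/p})\gg p^{-2g/3}$ for $L=p/\sqrt2$.

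On the other hand, write $h'=(h_1,\dots,h_{D-1})$. Poisson summation in $h_D$ gives
$$b_L(T_{a/p})=\sum_{v\in\mathbb Z^n}e^{-\pi|v|_2^2/2}\,L^{-n(D-1)}\sum_{T_a(h',\cdot)\equiv v\ (p)}w_L(h').$$
Each residue class of $h'$ modulo $p$ has Gaussian mass $O(1)$. By linearity in $h_1$, the number of classes in the inner sum is largest when $v=0$. By (G1)–(G3) it is then $O(p^{n(D-1)-g})$. So $b_L(T_{a/p})\ll p^{-g}$, a contradiction. ∎

## 4. Changing scale on a multilinear variety

For a prime $p\le P$, define $s\ge0$ by
$$p^{s+1}\le P<p^{s+2}.$$
Let $\mathcal K$ be the set of products of $Ds$ integers from $[1,p]$.

Let $\mathbf G$ be a system with $r_k$ forms of degree $k$, for $2\le k<D$. Put
$$Y=\{h\in(\mathbb Z^n)^D:G^{(k)}[h_I]=0\text{ for all }k\text{ and all }|I|=k\},\qquad \ell=\sum_kr_k\binom{D-1}{k-1}.$$
Each $h_i$ occurs in $\ell$ of these equations.

**Lemma 5.** *Suppose $\mathbf G$ has rank at least $g\ge2(2D+1)\ell$. For every real $D$-linear form $T$ and every $K\in\mathcal K$,*
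$$P^{-D(n-\ell)}\sum_{h\in Y}w_P(h)e(T(h))\le p^{D\ell}\,b_p(KT)+O(p^{-g/2}\log P).$$

*Proof.* Fix $i$ and write $h'=(h_j)_{j\ne i}$. Let $Z$ be the variety of those $h'$ for which the $\ell$ linear equations in $h_i$ are dependent. We first show that $\operatorname{codim}Z\ge g-\ell$.

A dependence has the form
$$\sum_k\ \sum_{|I|=k-1,\ i\notin I}a_{k,I}\cdot G^{(k)}[h_I,\cdot]=0.$$
Fix $a\ne0$, and choose $a_{k,I}\ne0$ with $k$ maximal. The solution set in $h'$ has dimension at most that of the cone defined by the terms of degree $k-1$. Substitute $h_j=y$ for $j\in I$ and $h_j=0$ otherwise. This pulls the cone back to $\{\nabla(a_{k,I}\cdot G^{(k)})=0\}$, so its codimension is at least $g$ by (G1). Letting $a$ vary proves the claim.

For $\mathbf L=(L_1,\dots,L_D)$, put
$$\Phi(\mathbf L,T)=\prod_jL_j^{-(n-\ell)}\sum_{h\in Y}\prod_jw_{L_j}(h_j)\,e(T(h)).$$
Suppose all $L_j$ lie in $[L_0,L_0^2]$ for some $L_0\ge p$. Obtain $\mathbf L'$ by replacing $L_i$ with $L_i'\le L_i/K_i$, where $K_i$ is a positive integer. We claim that
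$$\Phi(\mathbf L,T)\le\Phi(\mathbf L',K_iT)+O(p^{-g/2}).\tag{5}$$
For $h'\notin Z$, the sum over $h_i$ runs over a lattice of rank $n-\ell$, and (3) applies. The $h'\in Z$ contribute nonnegatively on the right. By (G2), applied to cubes of side $L_0$, their contribution on the left is
$$\ll L_0^{-(g-\ell)}\prod_jL_j^\ell\le L_0^{(2D+1)\ell-g}\le p^{-g/2}.$$
This proves (5).

Start from $\mathbf L=(P,\dots,P)$. In each of $s$ rounds, divide $L_1,\dots,L_D$ by $p$ in turn, using one of the $Ds$ factors of $K$ at each step. The scales then lie in $[p,p^2)$. Lower each to $p$, using $K_i=1$. The hypothesis of (5) holds at every step, and there are $O(\log P)$ steps.

Finally, write $1_Y$ as an integral of additive characters. Their phases are multi-affine of degree less than $D$, so Lemma 3 gives $\Phi((p,\dots,p),KT)\le p^{D\ell}b_p(KT)$. ∎

## 5. Induction on the degree

In this section $N\ge1$ is an integer, $\eta>0$ is fixed but arbitrary, and $p$ is a prime with $P^\eta\le p\le P$. We keep the notation $s,\mathcal K$. We prove the following statements, in any number $n$ of variables.

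**Proposition $E_D$ (equidistribution).** *Let $\mathbf F$ have at most $N$ forms, degrees at most $D$, and rank at least $C_DN$. Let $q_k\mid p^{ks}$. For every $P$-weight $u$ and all integer vectors $c_k$,*
$$\sum_{F^{(k)}(x)\equiv c_k\ (q_k)\ \forall k}u(x)=\prod_kq_k^{-r_k}\Big(\sum_xu(x)+O(P^np^{-N})\Big).$$

**Proposition $W_D$ (relative Weyl inequality).** *Let $\mathbf G$ have at most $N$ forms, degrees less than $D$, and rank at least $C_DN$. Let $f$ be a real polynomial of degree at most $D$, whose degree $D$ part has polarisation $T$. For every $P$-weight $u$, every integer vector $c$ and every $K\in\mathcal K$,*
$$\sum_{\mathbf G(x)=c}u(x)e(f(x))\ll P^{n-\mathcal D(\mathbf G)+\varepsilon}\Big(p^{3DN}b_p(KT)^{2^{-D}}+p^{-5DN}\Big).$$

The statement $E_1$ concerns the empty system and is trivial. We show that $E_{D-1}$ implies $W_D$, and that these two imply $E_D$.

### 5.1. Proof of $W_D$

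Put $\kappa=14D2^DN$ and $q_k=p^{ks}$. Then $C_{D-1}\kappa\le C_DN$ and $P^kp^{-2k}<q_k\le P^k$.

Let $\nu(x)$ be the indicator of the congruences $G^{(k)}(x)\equiv c_k\pmod{q_k}$. We have
$$1_{\mathbf G(x)=c}=\nu(x)\int e\big(\gamma\cdot(\mathbf G(x)-c)\big)\,d\gamma.$$
These phases can be absorbed in $f$ without changing $T$. It therefore suffices to bound $A_0=\sum_x\phi(x)$, where $\phi=u\,\nu\,e(f)$.

**Step 1: an auxiliary system.** In the variables $x,x',h_1,\dots,h_D$, consider the system whose forms of degree $k$ are
$$\Delta_{h_I}G^{(k)}(x),\quad\Delta_{h_I}G^{(k)}(x')\quad(|I|<k),\qquad G^{(k)}[h_I]\quad(|I|=k).\tag{6}$$
It has at most $2^{D+1}N\le\kappa$ forms. We claim its rank is at least that of $\mathbf G$.

Substitute $x=\lambda y$, $x'=\lambda'y$ and $h_i=\lambda_iy$. Each tuple in (6) becomes $G^{(k)}(y)$ times a polynomial in the $\lambda$'s. That polynomial contains the monomial $\lambda^{k-|I|}\prod_{i\in I}\lambda_i$, or its analogue with $\lambda'$, and none of the others does. So these polynomials are linearly independent. For suitable $\lambda$'s, a nontrivial linear combination of the forms (6) therefore becomes a nontrivial combination of the $G^{(k)}(y)$. The claim follows from (G1).

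Thus $E_{D-1}$ applies to every subsystem of (6), with $2P$ in place of $P$ and $\kappa$ in place of $N$.

**Step 2: differencing.** Let $\partial_h\phi(x)=\phi(x+h)\overline{\phi(x)}$, and put
$$A_j=\sum_{h_1,\dots,h_j}\sum_x\partial_{h_1}\cdots\partial_{h_j}\phi(x).$$
The product $\partial_{h_1}\cdots\partial_{h_j}\nu(x)$ is the indicator of the congruences
$$G^{(k)}(x)\equiv c_k,\qquad\Delta_{h_I}G^{(k)}(x)\equiv0\pmod{q_k}\qquad(I\subset\{1,\dots,j\},\ 1\le|I|\le k).\tag{7}$$
Those with $|I|=k$ do not involve $x$. Let $Y_j^*$ be the set of their solutions in $[-2P,2P]^{jn}$. By Step 1,
$$|Y_j^*|\ll\mu_jP^{jn+\varepsilon},\qquad\mu_j=\prod_kq_k^{-r_k\binom jk}.$$
Cauchy–Schwarz gives $|A_j|^2\le|Y_j^*|A_{j+1}$. Hence
$$|A_0|^{2^D}\le A_D\prod_{j=0}^{D-1}|Y_j^*|^{2^{D-1-j}}.\tag{8}$$

**Step 3: removing the congruences that involve $x$.** Take $j=D$, and let $X(x,h)$ be the indicator of those congruences in (7) that involve $x$. Write $\partial_hu=\partial_{h_1}\cdots\partial_{h_D}u$, and put
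$$W(h)=\sum_x\partial_hu(x)X(x,h),\qquad\Omega(h)=\sum_x\partial_hu(x),\qquad\rho=\prod_kq_k^{-r_k\sum_{i<k}\binom Di}.$$
Then $A_D=\sum_{h\in Y_D^*}W(h)e(T(h))$.

The function $U(x,x',h)=\partial_hu(x)\overline{\partial_hu(x')}$ is a $2P$-weight, and
$$\sum_{h\in Y_D^*}|W(h)-\rho\,\Omega(h)|^2=\sum_{x,x'}\sum_{h\in Y_D^*}U(x,x',h)\,(X(x,h)-\rho)(X(x',h)-\rho).$$
Expand the last product. By Step 1, each of the four terms equals
$$\pm\mu_D\rho^2\Big(\sum U+O(P^{(D+2)n}p^{-\kappa})\Big),$$
and the main terms cancel. Another application of Cauchy–Schwarz gives
$$A_D=\rho\sum_{h\in Y_D^*}\Omega(h)e(T(h))+O\big(\mu_D\rho P^{(D+1)n+\varepsilon}p^{-\kappa/2}\big).\tag{9}$$

**Step 4: applying Lemmas 3 and 5.** The function $\Omega$ is supported in $[-2P,2P]^{Dn}$ and has $\|\Omega\|_A\ll P^n$. On this box, $1/w_P(h)=\psi(h/P)$ for a fixed $\psi\in C_c^\infty$. Hence, for all $h$,
$$\Omega(h)=w_P(h)\int e(\xi\cdot h)\,d\mu(\xi),$$
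where $\mu$ has total variation $O(P^n)$.

Split the sum in (9) according to the values of all the $G^{(k)}[h_I]$. These are multiples of $q_k$ of size $O(P^k)$. Since $\sum_kkr_k\binom Dk=D\ell$, there are $O(\mu_DP^{D\ell})$ choices.

For each choice, apply Lemma 3 and then Lemma 5 with $g=C_DN\ge\kappa$. The hypothesis of Lemma 5 holds because $\ell\le2^{D-1}N$. We obtain
$$A_D\ll\mu_D\rho P^{(D+1)n+\varepsilon}\big(p^{D\ell}b_p(KT)+p^{-\kappa/2}\big).$$

Now use the identity
$$\sum_{i\le k}\binom Di+\sum_{j<D}2^{D-1-j}\binom jk=2^D,$$
which classifies the subsets of $\{1,\dots,D\}$ by their $(k+1)$st element, if any. It gives the exponent of $q_k$ in (8), and the case $k=1$ gives the exponent of $P$. Thus
$$|A_0|\ll P^{n+\varepsilon}\prod_kq_k^{-r_k}\big(p^{D\ell}b_p(KT)+p^{-\kappa/2}\big)^{2^{-D}}.$$
Finally, $\prod q_k^{-r_k}\le P^{-\mathcal D(\mathbf G)}p^{2DN}$, while $2^{-D}D\ell\le DN$ and $2^{-D-1}\kappa=7DN$. This proves $W_D$. ∎

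### 5.2. Large values

Let $\mathbf F=(\mathbf G,F)$ satisfy the hypotheses of $E_D$, where $F$ consists of the $r\ge1$ forms of degree $D$. Use the notation of Lemma 4 with $g=C_DN$. For $\alpha\in\mathbb T^r$, define
$$S^*(\alpha)=P^{-n+\mathcal D(\mathbf G)}\sup_{u,c}\Big|\sum_{\mathbf G(x)=c}u(x)e(\alpha\cdot F(x))\Big|,$$
where $u$ runs over $P$-weights.

Since $2^{-D}g/3\ge8DN$ and $p\ge P^\eta$, Proposition $W_D$ gives
$$S^*(\alpha)>(2p)^{-4DN}\quad\Longrightarrow\quad b_p(T_{K\alpha})>2p^{-g/3}\ \text{ for all }K\in\mathcal K.\tag{10}$$
In particular, such an $\alpha$ lies in $\mathcal E_{p,Ds}$. By Lemma 4, this set has measure at most $P^{-Dr}p^{2DN}$.

Given $0<\tau\le P^{-\eta}$, write $\tau=Z^{-4DN}$. If $Z\le P$, choose a prime $p\in[Z/2,Z]$ and apply (10) with a smaller value of $\eta$. This gives
$$\operatorname{meas}\{S^*>\tau\}\le P^{-Dr}\tau^{-1/2}.$$
The same bound is trivial if $Z>P$. Integrating it, we obtain
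$$\int_{S^*\le\tau}S^*(\alpha)\,d\alpha\le2P^{-Dr}\tau^{1/2}\qquad(\tau\le P^{-\eta}).\tag{11}$$

### 5.3. Proof of $E_D$

If there are no forms of degree $D$, use $E_{D-1}$. Otherwise put $q=q_D$, and detect $F(x)\equiv c_D\pmod q$ with the characters $a/q$. By $E_{D-1}$, the term $a=0$ gives the main term with an acceptable error.

For $a\not\equiv0$, split the sum according to the value of $\mathbf G(x)$. There are $O(\prod_{k<D}(P^k/q_k)^{r_k})$ possible values. These terms therefore contribute
$$\ll P^n\prod_{k\le D}q_k^{-r_k}\sum_{a\not\equiv0}S^*(a/q).$$

Since $0\in\mathcal E_{p,Ds}$, Lemma 4 shows that $a/q\notin\mathcal E_{p,Ds}$. Hence $S^*(a/q)\le(2p)^{-4DN}$ by (10).

If $|\gamma|\le P^{-D}$, then on $[-P,P]^n$ the factor $e(\gamma\cdot F(x))$ is a smooth function of $x/P$ with bounded derivatives. It can be absorbed in $u$, so $S^*(\alpha+\gamma)\asymp S^*(\alpha)$. The cubes of side $P^{-D}$ centred at the points $a/q$ are disjoint. Thus (11), with $\tau\asymp p^{-4DN}$, gives
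$$\sum_{a\not\equiv0}S^*(a/q)\ll p^{-2DN}.$$
This proves $E_D$ and completes the induction. ∎

### 5.4. The minor arcs

Let $\mathfrak M_k(\varpi)$ be the set of $\alpha\in\mathbb T^{r_k}$ with $|\alpha-a/q|_\infty\le P^{-k+\varpi}$ for some integer vector $a$ and some $1\le q\le P^\varpi$.

**Proposition 6.** *In the setting of §5.2, for every $\varpi>0$ there is $\delta>0$ such that*
$$\int_{\alpha\notin\mathfrak M_D(\varpi)}S^*(\alpha)\,d\alpha\ll P^{-Dr-\delta}.$$

*Proof.* Put $m=(D+g)r+1$. Take a prime $p\in[P^\eta,2P^\eta]$, with $\eta$ so small that $J:=Ds-m\ge0$ and $2p^{2D+m}\le P^\varpi$. By (11), it suffices to show that $S^*(\alpha)>(2p)^{-4DN}$ implies $\alpha\in\mathfrak M_D(\varpi)$.

The gradient of $\beta\mapsto b_p(T_\beta)$ is $O(p^D)$. So (10) shows that $K\alpha+\gamma\in\mathcal A_p$ whenever $K\in\mathcal K$ and $|\gamma|_\infty\le p^{-D-g}$.

Let $t$ be a product of $m$ primes not exceeding $p$. Then $tp^j\in\mathcal K$ for $0\le j\le J$. Consequently the cube of radius $p^{-J-D-g}$ centred at $t\alpha$ lies in $\mathcal E_{p,J}$.

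By Lemma 4, at most $p^{m-1}$ of these cubes can be pairwise disjoint. There are $\gg(p/\log p)^m$ values of $t$, so two of the cubes meet. Hence there are $1\le q\le p^m$ and $a\in\mathbb Z^r$ with
$$|q\alpha-a|_\infty\le2p^{-J}\le2P^{-D}p^{2D+m}.$$
Thus $\alpha\in\mathfrak M_D(\varpi)$. ∎

## 6. The major arcs

Put
$$\mathcal S(a/q)=q^{-n}\sum_{y\bmod q}e\big(a\cdot\mathbf F(x_0+My)/q\big),\qquad\mathcal J(\gamma)=\int_{\mathcal B}e(\gamma\cdot\mathbf F(x))\,dx.$$
The classical bounds for these lose a factor $R$ in the exponent. We avoid that loss with two facts about the log canonical threshold, lct.

* If an ideal on $\mathbb C^m$ is generated by forms of degree $j$ and its zero set has codimension at least $g$, then its lct is at least $g/j$. This follows from [FEM, Theorem 0.2].
* Restricting an ideal to a smooth subvariety not contained in its zero set does not increase its lct at any point [La, §9.5].

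**Lemma 7.** *Under the hypotheses of Theorem 1 or 2, there is $\lambda>R+1$ such that $\mathcal S(a/q)\ll q^{-\lambda}$ whenever $\gcd(a,q)=1$, and $\mathcal J(\gamma)\ll(1+|\gamma|)^{-\lambda}$.*

*Proof.* Let $g$ be the rank, and let $v$ be a place of $\mathbb Q$. Put $B_p=\mathbb Z_p^n$ and $B_\infty=[-4,4]^n$. We use maximum norms.

*Sublevel sets.* Fix $k$ with $r_k>0$. On $V=(\mathbb A^{r_k}\setminus0)\times\mathbb A^{(k-1)n}$, consider the ideal generated by the coordinates of
$$\Psi(a,h)=(a\cdot F^{(k)})[h_1,\dots,h_{k-1},\cdot].$$
By (G1) and the first fact, its restriction to each fibre over $a$ has lct at least $g/(k-1)$. By the second fact, the same is true on $V$.

It follows that, for $0<\omega<g/(k-1)$, the integral of $|\Psi|_v^{-\omega}$ is bounded uniformly in $v$. Here $h\in B_v^{k-1}$, and $a$ ranges over $|a|_p=1$ or $\frac12\le|a|_\infty\le2$. To see this, fix a log resolution over $\mathbb Q$. The change of variables formula gives finiteness at each place. At a prime of good reduction, compute on residue discs as in Denef's formula [De]. A disc meeting exactly $j$ divisors of the resolution contributes $O(p^{j-\dim V})$, and there are $O(p^{\dim V-j})$ such discs.

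Fix $a$ with $|a|_v=1$, and let $t\le1/2$ lie in the value group. Moving $a$ by at most $t$ changes $\Psi$ by $O(t)$. Markov's inequality therefore gives
$$\operatorname{meas}\{h\in B_v^{k-1}:|\Psi(a,h)|_v\le t\}\ll t^{\omega-r_k}.\tag{12}$$

*One degree.* Let $I_v$ be the integral, over $\mathbb Z_p^n$ or a subbox of $[-1,1]^n$, of the standard additive character evaluated at a polynomial with leading form $a\cdot F^{(k)}$. Differencing $k-1$ times bounds $|I_v|^{2^{k-1}}$ by
$$\operatorname{meas}\{h\in B_v^{k-1}:|\Psi(a,h)|_v\le1\},$$
up to a factor $O(\log^n(2+|a|))$ at infinity. In the real case, differencing first gives $\int\prod_j\min(1,|\Psi_j|^{-1})\,dh$. One splits the values of $\Psi$ into unit cubes and uses linearity in $h_1$ to compare each with the cube at the origin.

By (12), uniformly in $v$ and in the lower-order terms,
$$I_v\ll\max(1,|a|_v)^{-\lambda_k}\qquad\text{for any }0<\lambda_k<2^{1-k}\Big(\frac g{k-1}-R\Big).\tag{13}$$
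In both cases of Theorem 2 we have $g>(d2^d-1)R$. The upper limit in (13) then exceeds $Rd(2-2^{1-d})/(d-1)\ge2R$.

*Differing degrees.* Consider the local integral with frequency $\gamma=(\gamma_k)_k\in\mathbb Q_v^R$. Put $Q_k=\max(1,|\gamma_k|_v)$, and suppose $Q=\max Q_k>1$. Choose $k$ to maximise $(2D)^k\log Q_k$, and let $H=\max(1,\max_{j>k}Q_j)$. Then
$$H\le Q_k^{1/(2D)},\qquad Q_k\ge Q^{(2D)^{2-D}}.$$

Cut the domain into balls or boxes of size $1/H$, and rescale each to unit size. In the forms of degree greater than $k$, the terms of degree at least $k$ in the new variable now have bounded coefficients. At a finite place these coefficients are integral, so the terms can be deleted. At infinity the terms form a smooth amplitude, which is a superposition of linear phases of bounded total mass.

What remains has leading form $a\cdot F^{(k)}$ with $|a|_v\gg Q_kH^{-k}\ge Q_k^{1/2}$. By (13), the local integral is $O(Q^{-\lambda'})$, where
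$$\lambda'=(2D)^{2-D}2^{-D}(C_D/D-1)R.$$
Induction gives $C_D\ge4^DD^{D-1}$ for $D\ge2$, and hence $\lambda'>2R$.

Under either theorem, then, all local integrals decay with an exponent exceeding $2R\ge R+1$. This proves the bound for $\mathcal J$. The sum $\mathcal S(a/q)$ is the product of the local integrals at the primes $p\mid q$, and the product of their implied constants is $O(q^\varepsilon)$. ∎

Lemma 7 shows that the singular series and singular integral converge absolutely, with tails that decay by a power. Let
$$S(\alpha)=\sum_{x\in P\mathcal B,\ x\equiv x_0\ (M)}e(\alpha\cdot\mathbf F(x)),\qquad\text{so that}\qquad\mathcal N(P)=\int_{\mathbb T^R}S(\alpha)\,d\alpha.$$
Take $\mathfrak M=\prod_k\mathfrak M_k(\varpi_k)$, where $0<\varpi_k\le\varpi$ and $\varpi$ is small. Its arcs are disjoint, have total measure $\ll P^{-\mathcal D+O(\varpi)}$, and include every centre with denominator at most $P^{\min\varpi_k}$. On these arcs, comparing sums over residue classes with integrals gives
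$$S(a/q+\beta)=M^{-n}P^n\,\mathcal S(a/q)\,\mathcal J\big((P^k\beta_k)_k\big)+O(P^{n-1+O(\varpi)}).$$
Integrating and completing the series and integral yields, for some $\delta>0$,
$$\int_{\mathfrak M}S(\alpha)\,d\alpha=\sigma_\infty\prod_p\sigma_p\cdot P^{n-\mathcal D}+O(P^{n-\mathcal D-\delta}).\tag{14}$$

## 7. Proof of Theorem 1

We consider only degrees with $r_k>0$. Split the complement of $\mathfrak M$ according to the largest $k$ for which $\alpha_k\notin\mathfrak M_k(\varpi_k)$. On the $k$th piece, the variables $\alpha_j$ with $j<k$ are unrestricted. Integrating over them imposes the equations $F^{(j)}(x)=0$ for $j<k$.

Let $\varpi'=\max_{j>k}\varpi_j$, or $0$ if there is no such $j$. The variables $\alpha_j$ with $j>k$ range over a set of measure $\ll P^{-\sum_{j>k}jr_j+O(\varpi')}$. For each choice of them, the function
$$1_{P\mathcal B}(x)\,1_{x\equiv x_0\ (M)}\,e\Big(\sum_{j>k}\alpha_j\cdot F^{(j)}(x)\Big)$$
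has $A$-norm $\ll P^{\varepsilon+O(\varpi')}$. Indeed, its last factor is a function of period at most $P^{D\varpi'}$ times a smooth function of $x/P$ whose derivatives of order $i$ are $O(P^{i\varpi'})$.

Apply Proposition 6 to $(F^{(2)},\dots,F^{(k)})$ with $N=R$. The $k$th piece contributes
$$\ll P^{n-\mathcal D-\delta_k+\varepsilon+O(\varpi')},$$
where $\delta_k>0$ depends on $\varpi_k$ but not on $\varpi'$.

Choose the $\varpi_k$ in increasing order of $k$, each sufficiently small in terms of the earlier $\delta_j$. Then every piece saves a power of $P$. Together with (14), this proves (1). ∎

## 8. Proof of Theorem 2

We use Birch's form of Weyl's inequality [B, Lemmas 2.1–2.4]. Let $f$ be a real polynomial of degree at most $d$ whose degree $d$ part has polarisation $T$, and let $0<\theta\le1$. For a sum over any box in $[-P,P]^n$,
$$\Big|P^{-n}\sum e(f(x))\Big|^{2^{d-1}}\ll P^{\varepsilon-(d-1)n\theta}\,\#\big\{h\in\mathbb Z^{(d-1)n}:|h|_\infty\le P^\theta,\ \|T(h,e_j)\|<P^{-d+(d-1)\theta}\ \forall j\big\}.\tag{15}$$
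Here $\|\cdot\|$ is the distance to the nearest integer. The condition $x\equiv x_0\pmod M$ is an average of linear phases, so it may also be imposed.

**Large values.** Suppose that $t$ of the forms constitute a system $F'$ of rank at least $g'$. Choose a prime $q$ with
$$\tfrac12P^{d-(d-1)\theta}\le q\le P^{d-(d-1)\theta}.$$
Suppose $\alpha-\alpha'=a/q\ne0$ in $\mathbb T^R$, where $a$ is supported on these $t$ coordinates. As in [RM1] and in the proof of (4), write
$$S(\alpha)\overline{S(\alpha')}=\sum_z\sum_xe\big(\alpha\cdot\mathbf F(x)-\alpha'\cdot\mathbf F(x+z)\big).$$
The inner phase has leading form $a\cdot F'/q$. Every $h$ counted in (15) therefore satisfies $(a\cdot F')[h,\cdot]\equiv0\pmod q$.

Since $P^\theta\le2q$, facts (G1)–(G3) show that there are $O(P^{\theta((d-1)n-g')})$ such $h$. Hence $|S(\alpha)S(\alpha')|\ll P^{2n-2^{1-d}\theta g'+\varepsilon}$. Each coset of a subgroup of order $q^t$ thus contains at most one point of the set below, and
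$$\operatorname{meas}\{\alpha:|S(\alpha)|>P^{n-2^{-d}\theta g'+\varepsilon}\}\ll P^{-(d-(d-1)\theta)t}.\tag{16}$$

Let $g$ be the rank in case (a), and let $g=n-R+1$ in case (b). In both cases the rank is at least $g$, and $g>(d-1)2^dR$.

**A small pointwise saving.** Suppose $|S(\alpha)|>P^{n-2^{-d}\theta}$. By (G1), the matrix $(F_i[h,e_j])$ has rank $R$ outside a variety of codimension at least $g-R+1\ge1$. By (15) and (G2), some $h$ counted in (15) lies outside this variety.

Cramer's rule, applied to a nonzero maximal minor, gives $1\le q\ll P^{R(d-1)\theta}$ with $\|q\alpha_i\|\ll P^{-d+R(d-1)\theta}$ for all $i$. Taking $\theta$ small, we conclude that $|S(\alpha)|\le P^{n-2^{-d}\theta_0g}$ outside $\mathfrak M$, for some $\theta_0\in(0,1)$.

**Integration.** Divide $[\theta_0,1]$ into intervals of length at most $\varepsilon$, and apply (16) with $t=R$ and $g'=g$. The part of the minor arcs where $|S|>P^{n-2^{-d}g+\varepsilon}$ contributes
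$$\ll\max_{\theta_0\le\theta\le1}P^{n-dR-\theta(2^{-d}g-(d-1)R)+O(\varepsilon)}\ll P^{n-dR-\delta}.$$

In case (a), the remaining part contributes at most $P^{n-2^{-d}g+\varepsilon}$, which is acceptable.

In case (b), pass to an optimal system [BH, §3]. For equal degrees this is a unimodular change of the forms, after which the last $t$ forms are nonsingular for every $t$. These $t$ forms have rank at least $n-t+1$. Put
$$\tau_t=P^{n-2^{-d}(n-t+1)+\varepsilon}\qquad(1\le t\le R).$$
The remaining part lies in $\{|S|\le\tau_R\}$. By (16) with $\theta=1$, we have $\operatorname{meas}\{|S|>\tau_t\}\ll P^{-t}$. So this part contributes
$$\ll\tau_1+\sum_{t=1}^{R-1}\tau_{t+1}P^{-t}\ll P^{n-2^{-d}n+\varepsilon}.$$
This is acceptable because $n>d2^dR$. Together with (14), this proves (1). ∎
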